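\documentclass[11pt]{amsart}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true,linktocpage]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbf{E}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\p}{\mathbf{P}}
\newcommand{\SLE}{{\rm SLE}}
\newcommand{\CLE}{{\rm CLE}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CU}{\mathcal{U}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\se}{\mathsf{s}}
\newcommand{\nw}{\mathsf{n}}
\newcommand{\vv}{\mathsf{v}}
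\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fw}{\mathfrak{w}}

\begin{document}

\title[Metric limits of bipolar oriented maps with large faces]{Scaling limits of distances and random walk on bipolar oriented random planar maps with large faces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the metric structure of the infinite bipolar oriented random planar map whose face degrees are attracted to an $\alpha$-stable law. For $1<\alpha<\alpha_0$, where $\alpha_0\approx1.404$ is explicit, we show that the map has a Gromov--Hausdorff scaling limit, both for the graph distance and for the effective resistance, and that its simple random walk has a scaling limit. The limiting metrics do not depend on the details of the face weights. They are functions of the correlated pair of stable processes which describes $\SLE_\kappa(\kappa-4)$ on $\sqrt\kappa$-Liouville quantum gravity, $\kappa=4/(\alpha+1)$. The result covers every $\kappa\in[5/3,2)$. For all $\alpha\in(1,2)$ we prove tightness and show that the subsequential limits are non-trivial.
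\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\parindent 0 pt
\setlength{\parskip}{0.20cm plus1mm minus1mm}

\section{Introduction}

\subsection{Overview and setting}

A \emph{bipolar orientation} of a planar map is an acyclic orientation with one source and one sink. Kenyon, Miller, Sheffield and Wilson \cite{kmsw} encoded bipolar oriented maps by walks on $\Z^2$ with steps $(1,-1)$ and $(-i,j)$, $i,j\ge0$, a step of the second kind being a face of degree $i+j+2$. Kavvadias and Miller \cite{km1} considered face degrees with an $\alpha$-stable tail, $\alpha\in(1,2)$. They constructed the infinite volume map and proved that its walk converges to a correlated pair of stable processes. In \cite{km2} they identified this pair with the boundary length process of an $\SLE_\kappa(\kappa-4)$ curve on $\sqrt\kappa$-Liouville quantum gravity (LQG), where $\kappa=4/(\alpha+1)$. As they point out, a limit theorem for the walk is different from one for the metric structure of the map. The latter is the subject of this work.

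Metric scaling limits were first obtained for uniform maps \cite{lg,mie}. For undecorated maps with large faces, subsequential limits were found in \cite{lgm} and convergence was proved in \cite{cmr}. These proofs use bijections which record distances, and no such bijection is known for bipolar oriented maps. For bipolar oriented maps with small faces, the volume growth exponent was related to LQG in \cite{ghs,dg}, and \emph{directed} distances in triangulations were analyzed in \cite{bg}. Convergence of FK-weighted and tree-weighted maps to the LQG metric is the subject of the preprint \cite{oai}. The LQG metric is not a candidate limit in our setting, because the large faces become holes which paths cannot cross. The limiting metric therefore has to be constructed.

The works closest to ours in spirit are \cite{amy,my1,my2,dmmy}, which construct the geodesic and resistance metrics on non-simple $\CLE$ gaskets and obtain them as limits of critical percolation clusters. We take two ideas from them. The first is that small pieces lying in series between two touching holes give a priori lower bounds. The second, which goes back to \cite{gm}, is that two limits can be compared by making paths use pieces on which one limit is shorter than the other. Our proofs use only the walk and its stable limit.

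\subsection{Main results}

Fix $\alpha\in(1,2)$ and put $\beta=\alpha-1$. Let $Z=(X,Y)$ be a walk indexed by $\Z$ with $Z_0=0$ and i.i.d.\ increments, equal to $(1,-1)$ with probability $\fp_0$ and to $(-i,j)$ with probability $\fp_{i+j+2}$. We assume that
\begin{equation}\label{eq:steps}
\E[Z_1]=0\quad\text{and}\quad \fp_k\sim C_1k^{-\alpha-2}\ \text{ as } k\to\infty .
\end{equation}
The model of \cite{km1} is the case $\fp_k=C_1k^{-\alpha-2}$. With $N=(C_1n)^{1/\alpha}$, the process $W^N_t=N^{-1}Z_{\lfloor nt\rfloor}$ converges to the centered stable process $W=(\CX,\CY)$ whose jumps $(-x,y)$, $x,y>0$, have intensity $(x+y)^{-\alpha-2}dx\,dy$ (see \cite{km1}, and \cite{rg} for general tails).

Let $G$ be the infinite map encoded by $Z$. Its edges $e_t$ are indexed by $t\in\Z$. We root $G$ at the lower endpoint $\rho$ of $e_0$ and let $\mu_G$ be the degree measure. For $p\in\{1,2\}$ and vertices $x,y$ we set
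\[ d_p(x,y)=\inf\Big\{\sum_e|\theta(e)|^p:\ \theta\text{ is a finitely supported unit flow from $x$ to $y$}\Big\}. \]
Flows need not respect the orientation. Thus $d_1$ is the graph distance and $d_2$ is the effective resistance. For times $s,t$ we write $d_p(s,t)$ for the distance between the lower endpoints of $e_s$ and $e_t$. For large $n$ we define $\fa_p(n)$ by
\begin{equation}\label{eq:norm}
\E\big[\exp(-d_p(0,n)/\fa_p(n))\big]=1/2 .
\end{equation}
Rooted measured metric spaces are given the local Gromov--Hausdorff-vague topology, that is, Gromov--Hausdorff--Prokhorov convergence of the balls about the root of almost every radius (see \cite{noda}).

Let $\psi=\Gamma'/\Gamma$ and let $\alpha_0\approx1.404$ be the unique zero in $(1,2)$ of the decreasing function
\begin{equation}\label{eq:alpha0}
\alpha\mapsto\pi\cot(\pi\alpha)+\psi(2-\alpha)-\psi(1).
\end{equation}
The range $1<\alpha<\alpha_0$ contains all $\kappa\in[5/3,2)$.

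\begin{theorem}\label{thm:main}
Suppose that $\alpha\in(1,\alpha_0)$. There is a rooted measured space $(\CS,o,\mu)$ with two metrics $D_1,D_2$, all determined by $W$, such that
\begin{equation}\label{eq:conv}
\big(G,\ \fa_p(n)^{-1}d_p,\ \rho,\ (2n)^{-1}\mu_G\big)\longrightarrow(\CS,D_p,o,\mu),\qquad p=1,2,
\end{equation}
in distribution as $n\to\infty$, jointly with $W^N\to W$. The limit depends on the step distribution only through $\alpha$. The two metrics induce the same topology. The sequence $\fa_p$ is regularly varying with an index $\chi_p\in[2/\alpha-1,1/\alpha]$, and $(\CS,D_p)$ a.s.\ has Hausdorff dimension $1/\chi_p$.
\end{theorem}

Let $(S_k)$ be simple random walk on $G$ started from $\rho$.

\begin{theorem}\label{thm:walk}
Suppose that $\alpha\in(1,\alpha_0)$. Then $D_2$ is a.s.\ a recurrent resistance metric. Jointly with \eqref{eq:conv} for $p=2$, the conditional law given $G$ of $(S_{\lfloor 2n\fa_2(n)t\rfloor})_{t\ge0}$ converges in distribution to the law of the Markov process associated with $(\CS,D_2,\mu)$ and started from $o$.
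\end{theorem}

Here the spaces are embedded isometrically in a common space and paths carry the Skorokhod topology. In the full range of $\alpha$ we prove the following.

\begin{theorem}\label{thm:tight}
For every $\alpha\in(1,2)$ and $p\in\{1,2\}$, the spaces on the left of \eqref{eq:conv} are tight. In each subsequential limit, any two fixed distinct times are a.s.\ at positive distance. The map $G$ is a.s.\ recurrent, and the conclusion of Theorem~\ref{thm:walk} holds along every convergent subsequence.
\end{theorem}

We do not prove uniqueness of the limit for $\alpha\ge\alpha_0$. We also do not compute $\chi_p$, or show that $\CS$ is homeomorphic to the range of the $\SLE$ curve. The assumption $\alpha<\alpha_0$ is used in Lemma~\ref{lem:drift} to build chains of touching faces which run to infinity. The rest of the uniqueness proof needs only $\alpha<3/2$. That lemma adapts the argument of Gwynne and Pfeffer \cite{gp} for two independent stable processes. Although our processes are correlated, the function \eqref{eq:alpha0} which comes out is the same as theirs.

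Let us describe the proof. Two large faces which touch enclose a long chain of small submaps in series. We call a piece of such a chain a \emph{gate}. We first show that the distance across a gate is of the same order as the diameter of any other piece of the map of the same size. Next we cut the time axis into \emph{cells} at the faces larger than a small threshold, and show that a path cannot leave the neighborhood of a typical cell without crossing a gate. A geodesic might a priori visit only atypical cells. We exclude this by a Peierls argument, which takes place on the tree of nested cells and not on the map. It follows that gates carry almost all of the length of a geodesic, or of the energy of a current. Since a chain contains many independent gates, we may require these gates to have any property of positive probability. Given two subsequential limits, we require that the ratio of the two lengths of the gate lie below its median. This gives one inequality between the limits, and exchanging their roles gives the other.

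\subsection{Outline}

Section~\ref{sec:maps} contains deterministic facts about the encoding. Section~\ref{sec:est} proves the distance estimates, and Section~\ref{sec:limits} uses them to construct subsequential limits and prove Theorem~\ref{thm:tight}. The chains of faces are built in Section~\ref{sec:barriers} and the Peierls estimate is proved in Section~\ref{sec:peierls}. Section~\ref{sec:unique} proves Theorems~\ref{thm:main} and~\ref{thm:walk}.

We fix $p$ and drop it from the notation. Constants $c,C$ may change from line to line, and $\asymp$ means equality up to such constants.

\section{Bipolar oriented maps and lattice paths}\label{sec:maps}

\subsection{From lattice paths to graphs}

We call $Z_t-Z_{t-1}$ \emph{step $t$}, and set
\[ \se(t)=\max\{s<t:X_s<X_t\},\qquad \nw(t)=\min\{s>t:Y_s<Y_t\}. \]
The edges $e_{\se(t)}$ and $e_{\nw(t)}$ are the parents of $e_t$ in the southeast and northwest trees of \cite{kmsw}. At each vertex, the exploration passes from the rightmost incoming edge to the leftmost outgoing edge by a step $(1,-1)$. The vertices $\vv_\sigma$ of $G$ are therefore indexed by the times $\sigma$ of the steps $(1,-1)$, and
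\begin{equation}\label{eq:graph}
e_t\text{ goes from }\vv_{\se(t)+1}\text{ to }\vv_{\nw(t)}.
\end{equation}
This is all that we use about the encoding. The \emph{time reversal} $(X_t,Y_t)\mapsto(Y_{-t},X_{-t})$ preserves the law of $Z$, exchanges $\se$ and $\nw$, and reverses the edges.

For a set of times $I$, let $G[I]$ be the graph formed by the edges $e_t$, $t\in I$, and let $d_I$ be the distance in $G[I]$. For both values of $p$, distances satisfy the triangle inequality, decrease when edges are added, and are additive across a cut vertex.

\subsection{Disks and beads}

A time $t\in[a,a']$ is a \emph{cut edge} of $[a,a']$ if $Y>Y_t$ on $[a,t)$ and $X>X_t$ on $(t,a']$. By \eqref{eq:graph}, $e_t$ is then a bridge of $G[a,a']$ separating the earlier edges from the later ones. An interval $[u,v]$ is a \emph{disk} if $u$ and $v$ are cut edges of it. Its side lengths and its \emph{value} are
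\[ \ell=Y_u-Y_v,\qquad h=X_v-X_u,\qquad V=d_{[u,v]}(u,v). \]
We regard a disk $\fd$ as a finite path, and its weight $\fw(\fd)$ is the product of the probabilities of its steps. A \emph{bead} is a disk with $u<v$ and no other cut edges. Disks are exactly the concatenations of beads, the decomposition is unique, and $\ell,h,V$ are additive. Time reversal preserves $\fw$ and $V$ and exchanges $\ell$ and $h$.

The \emph{inner} vertices of a disk $[u,v]$ are the $\vv_\sigma$ with $\sigma\in(u,v]$, and its \emph{top edge} is $e_v$. The disk is \emph{sealed} if no edge outside $[u,v]$ is incident to an inner vertex. In that case $e_u$ and $e_v$ are the only edges joining the inner vertices to the rest of $G$.

\begin{lemma}\label{lem:seal}
Let $u<v$ be cut edges of $[a,a'-1]$, and suppose that $e_t$, $t\notin[u,v]$, is incident to an inner vertex of $[u,v]$. Then either $t\ge a'$ and $X_{a'}>X_u$, or $t<a$ and $Y_{a-1}>Y_v$.
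\end{lemma}
\begin{proof}
If $t>v$ then $\se(t)\in[u,v)$, so $X_v\ge X_t$ and hence $t\ge a'$. Moreover $X_{a'}>X_{\se(t)}\ge X_u$. The case $t<u$ is the time reversal.
\end{proof}

\subsection{Chains of faces}

Let $I=[a_0,\zeta)$, where step $a_0$ is a face. A \emph{chain} in $I$ is a sequence $a_0\le c_0<a_1\le c_1<\dots<a_\iota\le c_\iota$ of times in $I$, except that we allow $c_\iota=\infty$ when $\iota\ge1$. In that case the chain is \emph{pending}. With $a_{\iota+1}=\zeta$, we require that
\begin{itemize}
\item each finite $c_i$ is a cut edge of $[a_i,a_{i+1}-1]$;
\item $X_{a_{i+1}}\le X_{c_i}$ for $i<\iota$, and $Y\ge Y_{a_i-1}$ on $[a_i,c_i]\cap I$ for $i\ge1$.
\end{itemize}
For $0<i<\iota$ this says that the faces $a_i$ and $a_{i+1}$ share the edge $e_{c_i}$. We color $t\in I$ \emph{low} if it lies in some $[a_i,c_i]$ and \emph{high} otherwise, and give $e_t$ and $\vv_t$ the color of $t$.

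\begin{lemma}\label{lem:color}
Let $t$ be different from all the $c_i$.
\begin{enumerate}[(i)]
\item If $t\in I$, each endpoint of $e_t$ with index in $I$ has the color of $t$.
\item If $t\in I$ and $\se(t)\notin I$, then $t$ is low. If $t\in I$ and $\nw(t)\notin I$, then $t$ is low exactly when the chain is pending and $t\ge a_\iota$.
\item If $t\notin I$ and $\sigma=\nw(t)\in I$, then $\sigma$ is high exactly when $Y_\sigma<Y_{c_0}$. If $t\notin I$ and $\sigma=\se(t)+1\in I$, then $\sigma$ is high exactly when the chain is not pending and $X_\sigma>X_{c_\iota}$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $i\ge1$ and $t<a_i$, then $\nw(t)\notin[a_i,c_i]\cap I$, since otherwise $Y_{\nw(t)}<Y_{a_i-1}$. If $i<\iota$ and $t\ge a_{i+1}$, then $\se(t)\notin[c_i,a_{i+1})$, since otherwise $X_{\se(t)}<X_{a_{i+1}}\le X_{c_i}$. As $c_i$ is a cut edge, we also have $\nw(t)\le c_i$ for $t\in[a_i,c_i)$ and $\se(t)\ge c_i$ for $t\in(c_i,a_{i+1})$. Together with \eqref{eq:graph}, these facts give (i) and (ii).

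They also show that in the two cases of (iii), $\sigma$ is high exactly when $\sigma>c_0$, respectively $\sigma>c_\iota$. In the first case $\sigma$ is a strict running minimum time of $Y$ in $I$, and in the second $X\ge X_\sigma$ on $[\sigma,\zeta)$. This turns the conditions on $\sigma$ into the stated conditions on its level.
\end{proof}

\section{Distance estimates}\label{sec:est}

In this section and the next, $\alpha\in(1,2)$ is arbitrary. Let $T_k=\min\{t\ge0:Y_t=-k\}$. The edges $e_{T_k}$ form a branch of the northwest tree. Put
\[ B(k)=\max_{0\le i\le i'\le k}d_{[T_i,T_{i'}]}(T_i,T_{i'}),\qquad b(k)=\E[B(\lceil k\rceil)]. \]
Let $\fm_k$ be the disk which runs from the first cut edge of $[0,T_k]$ to $T_k$. Note that $V(\fm_k)\le B(k)$. The main estimate says that these two quantities have the same order.

\begin{proposition}\label{prop:b}
For $k,K\ge1$ and $x>0$ we have
\begin{equation}\label{eq:b}
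\p[B(k)>x\,b(k)]\le Ce^{-cx},\qquad cK^{1-\beta}\le b(Kk)/b(k)\le2K .
\end{equation}
For each $\delta>0$ there is $c_\delta>0$ such that, for all large $k$,
\begin{equation}\label{eq:lower}
\p\big[V(\fm_k)\ge c_\delta b(k),\ h(\fm_k)\ge c_\delta k\big]\ge1-\delta .
\end{equation}
\end{proposition}

To prove it, we bound the distance along the branch by the value of a disk, and then compare this disk with a sequence of i.i.d.\ beads.

\subsection{Comparison with disks}

The disk below consists of edges which can be reached from $e_0$ by directed paths. A related quarter-plane map is used for triangulations in \cite{bg}. On the level of walks, the construction is a variant of Tanaka's \cite{tanaka}.

\begin{lemma}\label{lem:cone}
For $k\ge1$ there is a disk $\fd_k$, determined by $Z$ and with $\ell(\fd_k)=k$, such that
\begin{enumerate}[(i)]
\item $d_{[0,T_k]}(0,T_k)\le V(\fd_k)$;
\item $\p[\fd_k=\fd]\le Ch(\fd)^\beta\fw(\fd)$ for every $\fd$;
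\item the variables $h(\fd_k)/k$ are tight.
\end{enumerate}
\end{lemma}
\begin{proof}
We build a path $Z^\uparrow$ from $0$ and times $0=t_0<t_1<\cdots$, keeping track of a \emph{floor} which starts at $0$. Given $Z^\uparrow_i$ and $t_i$, inspect step $t_i+1$ of $Z$. If adding it to $Z_i^\uparrow$ leaves the first coordinate strictly above the floor, add it and set $t_{i+1}=t_i+1$. Otherwise \emph{replace} it: add $(1,-1)$ instead, move the floor to $X^\uparrow_i$, and set $t_{i+1}=\nw(t_i)$. The inspected steps are i.i.d. Let $\fd_k$ be $Z^\uparrow$ stopped when $Y^\uparrow$ reaches $-k$.

(i) We have $Y^\uparrow_i=Y_{t_i}$ and $Y\ge Y_{t_i}$ on $[t_i,t_{i+1})$. Hence $\nw(t_i)=t_{\nw^\uparrow(i)}$, and $\fd_k$ ends at the index with $t_i=T_k$. Given $i\ge1$, let $i_0\le i$ be the last replaced step, or $1$ if there is none. On $[i_0,i]$ the path $Z^\uparrow$ copies $Z$ and $X^\uparrow\ge X^\uparrow_{i_0}$. Step $i_0$ of $Z^\uparrow$ and step $t_{i_0}$ of $Z$ both equal $(1,-1)$. It follows that $\se(t_i)+1=t_{\se^\uparrow(i)+1}$. By \eqref{eq:graph}, $i\mapsto t_i$ embeds the graph of $\fd_k$ in $G[0,T_k]$.

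(ii) Let $\varrho(x)=\p[X_1\le-x]/\fp_0$ for $x\ge1$. By \eqref{eq:steps}, this is a probability distribution with $\varrho(x)\asymp x^{-\alpha}$. Fix $\fd$ with $\ell(\fd)=k$. The first step of $Z^\uparrow$ is always $(1,-1)$. On $\{\fd_k=\fd\}$, a later replaced step must be the last step of $\fd$ from some level $x\in[1,h-1]$ to $x+1$, and any set of such levels can occur. A replacement at level $x$, when the floor is $x'$, multiplies the weight by $\varrho(x-x')$. Thus $\p[\fd_k=\fd]=\fp_0^{-1}\fw(\fd)R(h)$, where $R(h)\le Ch^\beta$ is the expected number of points in $[0,h)$ of a renewal process with step law $\varrho$.

(iii) Since $X$ increases by at most $1$ at each step, the ballot theorem gives
\begin{equation}\label{eq:ballot}
\p[X_1>0,\dots,X_t>0]=\E[X_t^+]/t\asymp t^{-\beta/\alpha}.
\end{equation}
We inspect at most $T_k$ steps, which is $O(k^\alpha)$ in probability. After the first step, the stretches between replacements are i.i.d. By \eqref{eq:ballot}, there are $O(k^\beta)$ of them in probability. By duality, a stretch visits each height above the floor $1/\fp_0$ times on average, so the increments of the floor have law $\varrho$. The final floor is therefore $O(k)$ in probability. The same holds for the final height above the floor, which is at most one plus the oscillation of the walk of inspected steps.
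\end{proof}

Let $U(k)$ be the total weight of the disks with $\ell\le k$. Let $\nu$ be the restriction of $\fw$ to beads, and let $\Phi(\lambda)=1-\nu(e^{-\lambda\ell})$.

\begin{lemma}\label{lem:renewal}
We have $U(k)\asymp k^{1-\beta}$, and $\Phi(\lambda)\asymp\lambda^{1-\beta}$ for $\lambda\le1$. The measure $\nu$ is a probability measure. The beads of $\fm_k$, read backward, form an i.i.d.\ sequence with law $\nu$, stopped just before the sum of the $\ell$'s exceeds $k$.
\end{lemma}
\begin{proof}
The weight $u_k$ of the disks with $\ell=k$ is the probability that $X>0$ on $[1,T_k]$. By Lemma~\ref{lem:cone}(ii) and (iii), $u_k\ge ck^{-\beta}$. For the upper bound, split $[0,t]$ into thirds. Apply \eqref{eq:ballot} to the first, its time reversal to the last, and the local limit theorem for $Y$ to the middle one. This gives
\[ \p\big[[0,t]\text{ is a disk with }\ell\le k\big]\le Ct^{-2\beta/\alpha}\min(1,kt^{-1/\alpha}), \]
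and the sum over $t$ is $O(k^{1-\beta})$. Now $(u_k)$ is the renewal sequence generated by $\nu$. It is bounded and not summable, so $\nu$ has mass $1$. The estimate for $\Phi$ follows from $\Phi(\lambda)^{-1}=\sum_ku_ke^{-\lambda k}$. Finally, the probability that $Z|_{[0,T_k]}$ ends with a given disk with $\ell\le k$ is the weight of that disk.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:b}]
\emph{Step 1. Tails.} The function $B$ increases by at most $1$ at each step. By the strong Markov property, $B(k+k')$ is at most $B(k)$ plus an independent copy of $B(k')$, also when $k$ is a stopping index. In particular $b$ is subadditive. Let $m(k)$ be one plus the smallest median of $B(k)$. Restarting each time the median is exceeded gives $\p[B(k)>i\,m(k)]\le2^{-i}$ for $i\in\N$. Hence $b\asymp m$, and the tail bound follows.

\emph{Step 2. Upper bound in terms of beads.} Beads have $V\ge1$, and $V=1$ has positive probability. We may thus define $\hat b(k)\ge1$ by $\nu(\min(V/\hat b(k),1))=k^{\beta-1}$. As $\hat b(k)k^{\beta-1}=\nu(\min(V,\hat b(k)))$ is non-decreasing,
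\begin{equation}\label{eq:hatb}
\hat b(Kk)\ge K^{1-\beta}\hat b(k).
\end{equation}
Use Lemma~\ref{lem:cone}(ii), bound $\min(V/\hat b,1)$ by its sum over the beads, and split the disk at a bead. For $A,M\ge1$ we get
\[ \sum_{i=1}^k\p\big[V(\fd_i)\ge\hat b(Ak),\,h(\fd_i)\le Mk\big]\le C(Mk)^\beta U(k)^2(Ak)^{\beta-1}\le CM^\beta A^{\beta-1}k . \]
Split the branch at a uniform index $i\le k$ and apply Lemma~\ref{lem:cone}(i) and (iii) to both parts. We find that for each $\delta>0$ there is $A$ with
\[ \p\big[d_{[0,T_k]}(0,T_k)>2\hat b(Ak)\big]\le\delta\quad\text{for all }k. \]
Now divide a branch of length $Lk$ into $L$ parts of length $k$. Then $B(Lk)$ is at most twice the largest of the $L$ corresponding copies of $B(k)$, plus the sum of the $L$ end-to-end distances. Hence, with $A=A(L)$,
\[ m(Lk)\le1+2\lceil\log_24L\rceil\,m(k)+2L\,\hat b(Ak). \]
Choose $L$ with $4\lceil\log_24L\rceil\le L^{1-\beta}$. By \eqref{eq:hatb}, the ratios $x_i=m(L^i)/\hat b(AL^i)$ satisfy $x_{i+1}\le1+2L+x_i/2$, so they are bounded. As $b$ is subadditive, we conclude that $b\le C\hat b$.

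\emph{Step 3. Lower bound.} Concatenate $\lceil Ak'^{1-\beta}\rceil$ independent beads, where $A\ge2$ and $1\le k'\le k$. Chebyshev's inequality for the truncated values and the bounds on $\Phi$, which apply to both $\ell$ and $h$, show that this disk satisfies
\[ \p[V<\hat b(k')]\le4/A,\quad \p[h<k']\le e^{1-cA},\quad \p[\ell>k]\le CA(k'/k)^{1-\beta}. \]
Take $A$ large and then $k'/k$ a small constant. By Lemma~\ref{lem:renewal}, with probability at least $1-\delta$ we have $V(\fm_k)\ge\hat b(k')$ and $h(\fm_k)\ge k'$. In particular $\hat b(k')\le Cb(k)\le Cb(k')$. Thus $b\asymp\hat b$, and \eqref{eq:lower} and the rest of \eqref{eq:b} follow.
\end{proof}

\subsection{Diameter bounds}

For an interval $I$, let $\Delta(I)$ be $2$ plus the maximum of $d_{[u,v]}(u,v)$ over the $[u,v]\subseteq I$ for which $X_u=\min_{[u,v]}X$ or $Y_v=\min_{[u,v]}Y$.

\begin{lemma}\label{lem:delta}
For all $q,k\ge1$ we have $\E[\Delta([0,k^\alpha])^q]\le C_qb(k)^q$.
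\end{lemma}
\begin{proof}
By time reversal, it suffices to treat the intervals with $Y_v=\min_{[u,v]}Y$. At a cost of $2$ we may assume that the minimum is first attained at $v$, so that $e_v$ is on the branch from $e_u$. Write $[u,v]$ as a union of dyadic intervals, at most two of each length. The branch meets such an interval $J$ in a segment of the branch started at the left endpoint of $J$, and successive segments are joined at a cost of $1$.

If $J$ has length $t$, the decrease of $Y$ on $J$ has exponential tails on the scale $t^{1/\alpha}$, by the strong Markov property. By \eqref{eq:b}, the largest cost of a segment in $J$ therefore has $L^q$ norm at most $C_qb(t^{1/\alpha})$. So the $L^q$ norm of $\Delta([0,k^\alpha])$ is at most $C_q\sum_i2^{i/q}2^{-i(1-\beta)/\alpha}b(k)$. The sum converges for large $q$.
\end{proof}

Let $B^-_s$ be the function $B$ for the walk reversed at time $s$. If $u$ minimizes $X$ on $[s,t]$, the lower endpoint of $e_u$ lies on the branch $s,\se(s),\se^2(s),\dots$. Hence
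\begin{equation}\label{eq:pair}
d(s,t)\le\Delta([s,t])+B^-_s\big(X_s-\min\nolimits_{[s,t]}X\big)+2 .
\end{equation}

\section{Subsequential limits}\label{sec:limits}

We use the following standard facts \cite{bertoin}. After a stopping time, $\CX$ immediately goes below its current value. The closed range of its running infimum is a $\beta$-stable regenerative set. In particular, $\CX$ passes below a given level by a jump, and its infimum before the jump is strictly above that level.

\subsection{Cut times}

For $W$ we write $T_y=\inf\{t\ge0:\CY_t=-y\}$. A \emph{cut time} of $[0,T_y]$ is a time $t$ with $\CY_t=\inf_{[0,t]}\CY$ and $\CX_t=\inf_{[t,T_y]}\CX$. Its \emph{level} is $-\CY_t$. Let $\CK(y)$ be the set of these levels, and let $H(y)$ be the increase of $\CX$ between the first cut time and $T_y$.

The two coordinates jump together, so the cut times form a compact set of continuity points of $W$. The right endpoint of an excursion of $\CY$ above its infimum is a.s.\ not a cut time, because these endpoints can be enumerated by stopping times. So $k\mapsto T_k$ is a homeomorphism from $\CK(y)$ onto the set of cut times.

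\begin{lemma}\label{lem:cut}
In any coupling in which $W^N\to W$ a.s., the rescaled set of cut edges of $[0,T_{\lfloor yN\rfloor}]$ converges in probability, for the Hausdorff distance, to the set of cut times of $[0,T_y]$. The set $y-\CK(y)$ is a $(1-\beta)$-stable regenerative set restricted to $[0,y]$, so it has no isolated points. Moreover $H(1)>0$ a.s.\ and
\begin{equation}\label{eq:logH}
\E[\log H(1)]\ge\psi(1-\beta)-\psi(1).
\end{equation}
\end{lemma}
\begin{proof}
A limit of cut edges cannot be a jump time, since $\CY$ jumps up and $\CX$ jumps down. It is therefore a cut time. Conversely, fix $0<2\eta<k_0\le y$ and $\delta>0$. Let $k_N$ be the largest $k\le k_0N$ such that $X\ge X_{T_k}-\delta N$ on $[T_k,T_{\lfloor yN\rfloor}]$. If $\CK(y)$ meets $(k_0-\eta,k_0)$, then $k_N\ge(k_0-\eta)N$ for large $N$. The index $k_N$ is a stopping time for the i.i.d.\ pieces $[T_k,T_{k+1}]$ read backward. Apply \eqref{eq:lower} to the $\lfloor\eta N\rfloor$ pieces which precede it. With probability tending to $1$ as $\delta\to0$, their first cut edge lies more than $\delta N$ below $X_{T_{k_N}}$, and it is then a cut edge of the whole interval. This proves the convergence of the levels, and hence of the times.

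In particular $(\ell(\fm_k),h(\fm_k))/k$ converges in law to $(1-\min\CK(1),H(1))$, and $H(1)>0$ by \eqref{eq:lower}. Let $K$ be independent of $Z$ with $\p[K\ge k]=e^{-\lambda k}$. By Lemma~\ref{lem:renewal},
\begin{equation}\label{eq:geom}
\p[\ell(\fm_K)=\ell,\ h(\fm_K)=h]=\Phi(\lambda)e^{-\lambda\ell}u(\ell,h),
\end{equation}
where $u(\ell,h)=u(h,\ell)$ is the weight of the disks with these side lengths. So the Laplace transform of $\lambda\ell(\fm_K)$ at $x$ is $\Phi(\lambda)/\Phi((1+x)\lambda)$. It converges as $\lambda\to0$, which shows that $\Phi$ is regularly varying. By Lemma~\ref{lem:renewal} the index is $1-\beta$. This identifies the law of $y-\CK(y)$, and shows that $\lambda\ell(\fm_K)$ converges to a Gamma$(1-\beta)$ variable.

For bounded increasing $F$, symmetrizing \eqref{eq:geom} gives
\[ \E[F(h(\fm_K))-F(\ell(\fm_K))]=\tfrac12\Phi(\lambda)\sum_{\ell,h}u(\ell,h)(F(h)-F(\ell))(e^{-\lambda\ell}-e^{-\lambda h})\ge0 . \]
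Hence $H(1)$ times an independent standard exponential variable stochastically dominates a Gamma$(1-\beta)$ variable. Taking expected logarithms gives \eqref{eq:logH}.
\end{proof}

\subsection{Cells and gates}\label{subsec:cells}

Let $r_j=2^{-j}$ for $j\in\Z$. The \emph{size} of a jump $(-x,y)$ is $x+y$, and a \emph{$j$-jump} is a jump of size at least $r_j$. Given its size, a jump is split uniformly between the two coordinates. A \emph{$j$-cell} is an interval $[a,a')$ between consecutive $j$-jumps. A \emph{window} is a finite union of $0$-cells. We use the same terms for $W^N$.

The duration of a $j$-cell and the oscillation of the path on it have exponential tails on the scales $r_j^\alpha$ and $r_j$, uniformly for $r_jN\ge1$. By Proposition~\ref{prop:b}, Lemma~\ref{lem:delta} and \eqref{eq:pair}, both $\Delta(I)$ and the $d$-diameter of a discrete $j$-cell $I$ have $L^q$ norm $O(b(r_jN))$ for every $q$. A window contains $O(2^{\alpha j})$ such cells. Therefore, for each $\delta>0$,
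\begin{equation}\label{eq:diam}
\max_{I\text{ a $j$-cell in the window}}\diam(I)\le2^{\delta j}b(r_jN)\quad\text{for all }j\ge j_0\text{ with }r_jN\ge1,
\end{equation}
with probability tending to $1$ as $j_0\to\infty$, uniformly in $N$.

For a jump time $a$, define $T_y^a$ and $\CK(a,y)$ from the path after time $a$. The jump times can be enumerated by stopping times, so Lemma~\ref{lem:cut} applies to $[a,T^a_y]$. A \emph{gate} is an interval $g=[u,v]$ bounded by two distinct cut times of $[a,T_y^a]$, where $y$ is rational. The pair $(a,y)$ is part of the data. We say that $g$ \emph{survives until} $t\geq T_y^a$ if the infimum of $\CX$ on $[T_y^a,t)$ exceeds $\CX_v$. The time reversals of these objects are also called gates.

Given a sequence of values of $N$ tending to infinity, we pass to a subsequence and use Skorokhod's representation theorem to arrange that the following hold a.s.
\begin{itemize}
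\item $W^N\to W$, and the cut edges converge for all $(a,y)$, in both time directions. We identify each cell with its discrete counterpart, and each gate with the disk bounded by the nearest discrete cut edges.
\item $d(\lfloor ns\rfloor,\lfloor nt\rfloor)/b(N)\to D(s,t)$ for all $s,t\in\Q$.
\item After division by $b(N)$, the quantities $\Delta(I)$ and $\diam(I)$ converge for every cell, and the value converges for every gate. From now on $\Delta(I)$, $\diam(I)$ and $V(g)$ denote the limits.
\item $b(r_jN)/b(N)\to b_j$ for all $j\in\Z$.
\end{itemize}
For the gates, consider the value of the disk from a cut edge to the end of the interval, as a function of the level of the cut edge. By \eqref{eq:b}, these functions are tight and asymptotically equicontinuous, so their graphs converge along a subsequence to the graph of a continuous function on $\CK(a,y)$. Also by \eqref{eq:b},
\begin{equation}\label{eq:bj}
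2^{-1-(j-i)}\le b_j/b_i\le C2^{-(1-\beta)(j-i)}\qquad(i\le j).
\end{equation}

A \emph{$j$-block} is an interval $[T^a_{mr_j},T^a_{(m+1)r_j}]$. We \emph{decorate} a cell with its increments, with $\Delta$, and with the values of the gates whose defining intervals it contains. We decorate a block with its increments and the values of the gates bounded by its cut times. Two properties pass from the walk to the limit.
\begin{enumerate}[(L1)]
\item The decorated $j$-cells are i.i.d.\ and independent of the $j$-jumps, except that the cell containing $0$ is biased by its duration.
\item For a stopping jump time $a$, the decorated $j$-blocks after $a$ are i.i.d.\ and independent of the path up to time $a$.
\end{enumerate}
We will also consider two subsequential limits, possibly for different step distributions, coupled so that they share $W$ and are conditionally independent given $W$. The second is denoted by primes. By (L1) and (L2), given $W$ the decorations of the different cells, or blocks, are independent, and the law of each depends only on its own increments. So (L1) and (L2) hold for the pair of decorations, as does invariance under time reversal. Everything below applies to such a pair.

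\subsection{Marked gates}

Fix a small $c_*>0$. \emph{The gate of a $j$-block} runs from its first cut time $u$ to the last cut time $v$ at which $\CY$ is at least $c_*r_j$ above its final value. Let $E_j$ be the event that $u<v$, that the final value of $\CX$ exceeds $\CX_v+c_0r_j$, and that
\[ c_0b_j\le V([u,v])\le b_j/c_0 . \]
We can choose $c_*$ and then $c_0>0$ so that $\p[E_j]\ge3/4$ for all $j$. Indeed, \eqref{eq:b} and \eqref{eq:lower} control the value from $u$ to the end of the block. For small $c_*$ the level of $v$ is close to the final level, so the part after $v$ is negligible by \eqref{eq:b}. The condition on $\CX$ follows from $H>0$.

A \emph{marking at level $j$} is an event for a decorated $j$-block which is contained in $E_j$ and has probability at least $1/4$. When it occurs, the gate of the block is \emph{marked}. We use the same event for time-reversed blocks. The \emph{trivial marking} is $E_j$ itself.

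\begin{lemma}\label{lem:mark}
There is $c>0$ with the following property. Fix a stopping jump time $a$, a rational $y$, an open interval $O\subset(0,y)$ and a marking at level $j$. Consider the $j$-blocks whose levels lie in $O$. The probability that at least $k$ of them meet $\CK(a,y)$, but none of them has a marked gate surviving until $T_y^a$, is at most $(1-c)^{k/2-1}$.
\end{lemma}
\begin{proof}
First note that $c'=\p[\inf_{[0,T_1]}\CX>-c_0]$ is positive. Indeed, condition on having no jumps larger than $\delta$ for a time $C\delta^\beta$. During this time $W$ is a drift of order $\delta^{-\beta}$ in the direction $(1,-1)$ plus a martingale of variance $O(\delta)$.

Now reveal the blocks in decreasing order. Suppose that block $m$ meets $\CK(a,y)$. The highest level at which it does so is a stopping time for the excursions of $\CY$ read backward. Hence the earlier part of the block is a fresh piece of $W$. With conditional probability at least $c'$, the process $\CX$ then stays above its value at the start of block $m$ minus $c_0r_j$, all the way until $T^a_y$. By (L2), block $m-1$ is independently marked with probability at least $1/4$. If both events occur, its gate survives. Each such trial uses two blocks.
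\end{proof}

The endpoints of a surviving gate are cut times of $[a,T^a_y]$. If $\CK(a,y)$ meets $O$, the number of blocks in the lemma tends to infinity with $j$, as $\CK(a,y)$ has no isolated points. This number depends only on $W$. So the rate at which marked gates appear is the same at all scales and for all markings.

\begin{lemma}\label{lem:enclose}
For each $\delta>0$ there is $\Lambda$ such that, for every $j\in\Z$, the following holds with probability at least $1-\delta$. There are gates in $(-\Lambda r_j^\alpha,-r_j^\alpha)$ and in $(r_j^\alpha,\Lambda r_j^\alpha)$, both with value at least $b_j/\Lambda$. For large $N$, these two gates and the disk which they span are sealed.
\end{lemma}
\begin{proof}
Consider the event that there are jump times $a<0<a'$, a rational $y<\CY_a-\CY_{a-}$ with $T_y^a<a'$, and cut times $c<0<c'$ of $[a,T_y^a]$, such that
\[ \CX_{a'}<\CX_c\le\CX_{c'}<\inf\nolimits_{[T_y^a,a')}\CX . \]
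It has positive probability. Indeed, take $y=1$. By the compensation formula, with positive probability there is such an $a$ for which $0$ lies strictly between the first cut time $c$ and $T_1^a$. By Lemma~\ref{lem:cut}, there is then a cut time $c'>0$ with $\CX_{c'}<\CX_{T^a_1}$, and a large jump may occur right after $T_1^a$.

By scaling, such configurations occur in arbitrarily small neighborhoods of $0$ with positive probability. By Blumenthal's law they do so a.s. Thus with high probability there is one in which $|a|,|c|,c',a'$ lie between two positive constants. Rescale, and apply Lemma~\ref{lem:mark} near $c$ and $c'$ with the trivial marking. The resulting disks are sealed by Lemma~\ref{lem:seal}, and \eqref{eq:bj} gives the bound on the values.
\end{proof}

\subsection{Tightness}

\begin{proof}[Proof of Theorem~\ref{thm:tight}]
Work along a subsequence as above. Call a nested sequence of cells, one for each $j\ge0$, a \emph{point}. Each time determines a point, and the points in a window form a compact space. By \eqref{eq:diam} and \eqref{eq:bj}, $D$ extends to a continuous pseudo-metric on the points. Let $\CS$ be the quotient by $\{D=0\}$, let $o$ be the image of time $0$, and let $\mu$ be the image of Lebesgue measure. It has full support. Choosing one rational time in each $j$-cell and letting $j\to\infty$ shows that the part of the map in any window converges in the Gromov--Hausdorff--Prokhorov sense.

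On the event of Lemma~\ref{lem:enclose}, every path from $[-r_j^\alpha,r_j^\alpha]$ to the complement of $[-\Lambda r_j^\alpha,\Lambda r_j^\alpha]$ crosses one of two gates. So for large $N$ the distance, or the effective resistance, between these two sets is at least $b(N)b_j/(3\Lambda)$. Letting $j\to-\infty$ shows that balls about the root lie in windows, uniformly in $N$. This gives convergence in the local topology, and for $p=2$ it gives recurrence. Letting $j\to\infty$ shows that a.s.
\begin{equation}\label{eq:pos}
\inf_{|t|\ge\epsilon}D(0,t)>0\quad\text{for every }\epsilon>0 .
\end{equation}
By stationarity, the same holds around any fixed time. As $0<D(0,1)<\infty$, the ratio $\fa(n)/b(N)$ converges along the subsequence to a positive constant. So we may replace $b(N)$ by $\fa(n)$, and $\fa(n)\asymp b(N)$.

For the random walk we use \cite[Theorem~1.9]{noda}, which extends \cite{croydon}. It concerns random recurrent networks which, after resistances are divided by $A_n$ and the degree measure by $A_n'$, converge in law in the local topology. It makes two further assumptions. The first is that the rescaled resistance from the root to the complement of the ball of radius $r$ tends to infinity in probability as $n\to\infty$ and then $r\to\infty$. The second is an entropy condition, which holds if each ball is covered by $2^{Ck}$ balls of radius $2^{-k}$ for all $k\ge k_0$, with probability tending to $1$ as $k_0\to\infty$ uniformly in $n$. The conclusion is that the limit is a recurrent resistance space, and that the walks sped up by $A_nA_n'$ converge jointly with the spaces. We have just verified the first assumption. The second follows from \eqref{eq:diam} and \eqref{eq:b}, since for $r_jN<1$ a window has only $O(2^{\alpha j})$ vertices.
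\end{proof}

\section{Barriers}\label{sec:barriers}

From now on $\alpha<\alpha_0$, so that $\beta<1/2$. We will place finitely many marked gates in each cell. Unless the cell and its neighbors are in an exceptional relative position, these gates prevent paths from traveling.

\subsection{Chains to infinity}

Start from a stopping time $a_0$ and a number $y_0>0$. Given $(a_i,y_i)$, let $\tau_i$ be the first time after $a_i$ at which $\CY$ has decreased by $y_i$, and let $c_i$ be the first cut time of $[a_i,\tau_i]$. Set
\begin{equation}\label{eq:chain}
a_{i+1}=\inf\{t>\tau_i:\CX_t<\CX_{c_i}\},\qquad y_{i+1}=\CY_{a_{i+1}}-\CY_{a_{i+1}-}.
\end{equation}

\begin{lemma}\label{lem:drift}
The sequence $\log y_i$ is a random walk with positive drift. In particular $a_i\to\infty$ a.s.
\end{lemma}
\begin{proof}
The $a_i$ are stopping times, so the ratios $y_{i+1}/y_i$ are i.i.d.\ by scaling. Each has the law of $H(1)\xi$, where $\xi$ is an independent copy of the jump of $\CY$ at the first passage of $\CX$ below $-1$. Let $x$ be the distance of $\CX$ from $-1$ just before this passage, and let $x'$ be the overshoot. By the compensation formula, given $x$ the pair $(x',\xi)$ has density proportional to $(x+x'+\xi)^{-\alpha-2}$. So $\xi$ has the law of $x'$, which is the overshoot of a $\beta$-stable subordinator over $1$. Its density is $\pi^{-1}\sin(\pi\beta)x^{-\beta}(1+x)^{-1}$. Hence $\E[\xi^s]=\sin(\pi\beta)/\sin(\pi(\beta-s))$ for small $s$, and $\E[\log\xi]=\pi\cot(\pi\beta)$. By \eqref{eq:logH}, the drift is at least \eqref{eq:alpha0}, which is positive. The last claim holds because the jumps of $W$ are locally bounded.
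\end{proof}

\subsection{The gates of a cell}

Two $j$-cells $I=[a,a')$ and $J=[a'',a''')$ with $a'\le a''$ are \emph{$X$-neighbors} if
\begin{equation}\label{eq:adj}
\max\big(\inf\nolimits_I\CX,\ \inf\nolimits_J\CX\big)<\inf\nolimits_{t\in[a',a'']}\min(\CX_t,\CX_{t-}).
\end{equation}
We define $Y$-neighbors in the same way. Equality in \eqref{eq:adj} has probability zero. Let $\CN^k[A]$ be the set of cells within $k$ steps of $A$ in the resulting graph.

In the discrete map, $e_t$ and $\vv_t$ \emph{belong} to the cell containing $t$. A \emph{link} from $J$ to $I\ne J$ is an edge of $J$ with an endpoint in $I$. For large $N$, \eqref{eq:graph} shows that $J$ is then a later $X$-neighbor or an earlier $Y$-neighbor of $I$. In the first case, the limit points of the rescaled $X$-coordinates of the links lie in the closed range $C^X(J)$ of the running infimum of $\CX$ on $J$. In the second case, the limit points of their $Y$-coordinates lie in the time-reversed analog $C^Y(J)$.

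Fix a dyadic $\epsilon\in(0,1)$, an integer $L$, and a marking at level $j+L$. We rescale so that $r_j=1$, and write a $j$-cell as $I=[0,\zeta)$ with $W_0=0$. Let $M$ be the largest integer with $T_{M\epsilon}<\zeta$. For $1\le m\le M$, \emph{barrier $m$} is the sequence \eqref{eq:chain} with $a_0=T_{(m-1)\epsilon}$ and $y_0=\epsilon$. By Lemma~\ref{lem:drift}, there is a last index $\iota$ with $a_\iota<\zeta$. If $\tau_\iota\ge\zeta$, we say that the barrier is \emph{pending at} $a_\iota$.

For every barrier and every $i$ with $\tau_i<\zeta$, we look for a marked gate $[u,v]\subset[c_i,\tau_i)$. It should be defined from the jump time $a_i$, or from $0$ if $i=0$, and survive until $\min(a_{i+1},\zeta)$, and both coordinates of $W_v-W_u$ should be at most $\epsilon^3$ in absolute value. We do the same for the time reversal of $I$. The cell is \emph{complete} if all these gates can be chosen, pairwise disjoint, and their number is at most $L$. We then fix such a choice as a function of the decorated cell, and call them \emph{the gates of $I$}.

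\begin{lemma}\label{lem:complete}
For fixed $\epsilon$, the probability that a cell is complete tends to $1$ as $L\to\infty$, uniformly in $j$ and in the marking.
\end{lemma}
\begin{proof}
Shorten $[a_i,\tau_i]$ slightly, so that it ends at a rational level. Then $c_i$ is still its first cut time. After the shortened interval, $\CX$ stays a positive distance above $\CX_{c_i}$ until it jumps below at time $a_{i+1}$. There are infinitely many cut times just after $c_i$. So for the finitely many required gates we can choose distinct cut times, and small rational intervals of levels around them, such that any surviving gates in these intervals have the stated properties. These choices depend only on $W$ and range over a countable set. Apply Lemma~\ref{lem:mark} to a finite subset which contains them with high probability.
\end{proof}

\subsection{Channels}

Let $I$ be complete. For large $N$, each barrier gives a chain in the sense of Lemma~\ref{lem:color}. Its first time is the start of $I$, its faces are $a_1,\dots,a_\iota$, and its cut edges are the top edges of its gates. For $0\le m\le M$, \emph{channel $m$} consists of the edges and vertices of $I$ which are high for barriers $1,\dots,m$ and low for the others.

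Let $\eta_m$ be the value of $\CY$ at the right endpoint of the first gate of barrier $m$, with $\eta_0=0$ and $\eta_{M+1}=\inf_I\CY$. Let $x_m$ be the value of $\CX$ at the right endpoint of its last gate, or $+\infty$ if the barrier is pending. The two \emph{traces} of channel $m$ are the intervals
\[ P_m^Y=[\eta_{m+1},\eta_m],\qquad P_m^X=\Big[\max_{m'\le m}x_{m'},\ \min_{m'>m}x_{m'}\Big]\cap\big[\inf\nolimits_I\CX,\ \sup\nolimits_I\CX\big]. \]
Each $P_m^Y$ has length at most $2\epsilon$, and the $P_m^X$ have disjoint interiors. By Lemma~\ref{lem:color}(iii), every link from an earlier cell arrives in some channel. Also, if $J$ has a link into channel $m$ for infinitely many $N$, then $C^Y(J)$ meets $P^Y_m$ or $C^X(J)$ meets $P_m^X$, according as $J$ is earlier or later than $I$.

Let $\Xi$ be the number of distinct times at which barriers are pending. By Lemma~\ref{lem:color}(ii), links from $I$ to earlier cells lie in channel $0$. A link $e_t$ from $I$ to a later cell is low exactly for the barriers pending at times at most $t$, which leaves at most $\Xi+1$ possible color patterns. So there is a set of at most $\Xi+2$ channels, determined by the limiting cell, outside which no channel contains a link from $I$. Let $\CU^Y$ be the union of the $Y$-traces of these channels and of the intervals $[\CY_v,\CY_u]$ for the first gates. Let $\CU^X$ be the union of the intervals $[\CX_u,\CX_v]$ for the last gates.

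A \emph{defect with center $I$} is one of the following, or the analogous object for the time-reversed barriers.
\begin{enumerate}[(D1)]
\item The single cell $I$, if it is not complete.
\item A pair $(I,J)$, where $J$ is an earlier $Y$-neighbor with $C^Y(J)\cap\CU^Y\ne\emptyset$, or a later $X$-neighbor with $C^X(J)\cap\CU^X\neq\emptyset$.
\item A triple $(I,J,J')$ of distinct cells such that, for some $m$, the cell $J$ is an earlier $Y$-neighbor with $C^Y(J)\cap P_m^Y\ne\emptyset$, and $J'$ is either another such cell or a later $X$-neighbor with $C^X(J')\cap P_m^X\ne\emptyset$.
\end{enumerate}
A path \emph{visits} a cell if it contains an edge or a vertex of that cell.

\begin{proposition}\label{prop:confine}
Suppose that no cell of $\CN^2[I]$ is the center of a defect. Then for large $N$ the gates of these cells are sealed. Moreover, a path which starts in $I$ and uses none of their top edges visits only cells of $\CN^2[I]$.
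\end{proposition}
\begin{proof}
By Lemma~\ref{lem:seal}, a gate of a barrier can fail to be sealed in only two ways: it is a first gate and receives a link from an earlier cell, or it is a last gate and receives a link from a later cell. Both would give a defect (D2).

Let $J'\in\CN^2[I]$, and let $\vv$ be a vertex of $J'$ which receives a link from a cell $J$. The \emph{pocket} of $\vv$ consists of the edges and vertices which can be reached from $\vv$ without leaving $J'$ or using a top edge. If $J$ is earlier than $J'$, Lemma~\ref{lem:color}(i) shows that the pocket lies in one channel. Since there is no defect (D2), the pocket contains no link from $J'$. Since there is no defect (D3), it receives no link from a cell other than $J$. If $J$ is later, the time-reversed barriers give the same conclusions.

A path changes cells only at links. If our path leaves $I$, it first does so at a link from some cell $J\in\CN^1[I]$, possibly $J=I$. From then on, whenever it enters another cell along a link from $J$, it is in a pocket and can only return to $J$ along a link from $J$. Inside $J$, it cannot reach a vertex which receives a link, because the pocket of that vertex would contain a link from $J$. So the path stays in $\CN^1[J]$.
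\end{proof}

Whether a tuple of neighboring cells is a defect depends on the decorated cells and on $k\in\{0,1,2\}$ \emph{offsets}. The offset of $J$ is the difference of the values of $\CX$, or of $\CY$ for a $Y$-neighbor, at the left endpoints of $J$ and $I$. Take independent decorated cells and compute the expected Lebesgue measure of the set of offsets for which the intersections in the definition are non-empty. For (D1), take the probability instead. The sum over the finitely many kinds of defect is the \emph{defect mass}.

\begin{lemma}\label{lem:mass}
The defect mass is at most $\p[I\text{ is not complete}]+C\epsilon^{1-2\beta}$.
\end{lemma}
\begin{proof}
The part of a $\beta$-stable regenerative set in a unit interval is covered on average by $O(x^{-\beta})$ intervals of length $x\le1$. The oscillation on a cell has exponential tails. Hence the offsets for which $C^X(J)$, or $C^Y(J)$, meets a given interval of length $x$ have expected measure at most
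\begin{equation}\label{eq:hit}
C(x^{1-\beta}+x).
\end{equation}
The variable $-\inf_I\CY$ is exponential, by the strong Markov property. So $\E[M]\le C/\epsilon$. By \eqref{eq:hit} and concavity, the contribution of (D3) is at most
\[ C\epsilon^{1-\beta}\,\E\sum_{m=0}^M\big(\epsilon^{1-\beta}+|P^X_m|^{1-\beta}+|P^X_m|\big)\le C\epsilon^{1-\beta}\epsilon^{-\beta}. \]

We next bound $\E[\Xi]$. After a stopping time in the cell, the probability that $\CY$ fails to decrease by $y$ before $\zeta$ is at most $Cy$. By the compensation formula, the pending times at which $\CY$ jumps by at least $\epsilon$ contribute at most $C\int_\epsilon^1y\cdot y^{-\alpha-1}dy\le C\epsilon^{-\beta}$. Given that a barrier starts before $\zeta$, the probability that it is pending at a smaller jump is at most $C\sum_i\E[y_i;\,y_i<\epsilon]$. This is $O(\epsilon)$, because the transient walk $\log y_i$ visits each unit interval a bounded number of times on average. Summing over the barriers gives $O(1)$. Thus $\E[\Xi]\le C\epsilon^{-\beta}$.

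By \eqref{eq:hit}, (D2) now contributes at most $C\epsilon^{-\beta}\epsilon^{1-\beta}+C\epsilon^{-1}\epsilon^{3(1-\beta)}\le C\epsilon^{1-2\beta}$.
\end{proof}

\section{A Peierls estimate}\label{sec:peierls}

Let $A$ be a finite set of $j$-cells, $j\ge0$. For $0\le i\le j$, let $A_i$ be the set of $i$-cells which contain a member of $A$. For $z>1$ we put
\[ \|A\|=\|A\|_z=\sum_{i=0}^jz^{j-i}|A_i| . \]
We will show that defects make up a small part of every set $A$, in comparison with $\|A\|$. From now on $A$ lies in a fixed window. Constants in almost sure bounds may be random and may depend on $z$ and the window, but they do not depend on $j$, $A$, $\epsilon$ or $L$.

\begin{proposition}\label{prop:peierls}
Fix markings at the levels in an infinite deterministic set $\CJ\subseteq\N$. Almost surely, for every window, $z>1$ and $\delta>0$, there are $\epsilon$ and $L$ with the following property. For all large $j$ with $j+L\in\CJ$,
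\[ |A\cap\CB_j|\le\delta\|A\|\quad\text{for every set $A$ of $j$-cells in the window}. \]
Here $\CB_j$ is the set of $j$-cells $I$ such that $|\CN^4[I]|>L$ or $\CN^2[I]$ contains the center of a defect.
\end{proposition}

We number the cells from the first $0$-jump after time $0$. By absolute continuity we may ignore the bias in (L1). The cells contained in a $0$-cell form a Galton--Watson tree with geometric offspring distribution. Its first $j$ generations are determined by the $\sigma$-algebra $\mathcal F_j$ generated by the sequence of sizes of the $j$-jumps.

\begin{lemma}\label{lem:animal}
There is $c=c(z)>0$ such that the following holds for small $\vartheta$. Let $\mathfrak B$ be a random family of sets of $j$-cells with $\p[A\in\mathfrak B\,|\,\mathcal F_j]\le\vartheta^{|A|}$ for each $A$. Then, off an event of probability $C\vartheta^{1/2}2^{-j}$, every $A\in\mathfrak B$ in the window satisfies $|A|\le\vartheta^c\|A\|$.
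\end{lemma}
\begin{proof}
Let $S(A)=\sum_i|A_i|$ be the size of the forest spanned by $A$. There are at most $4^S$ plane forests of size $S$, and the binomial moments of a geometric variable grow exponentially. So the expected number of sets with $S(A)=S$ is at most $CC_2^S$, where $C_2$ depends only on $\alpha$. Let $K\asymp\log(1/\vartheta)$ be the largest even integer with $\vartheta^{1/2K}\le1/(2C_2)$. The expected number of non-empty $A\in\mathfrak B$ with $S(A)\le K|A|$ is at most
\[ \sum_{S>j}CC_2^S\vartheta^{1/2}\vartheta^{S/2K}\le C\vartheta^{1/2}2^{-j}. \]
Every other $A\in\mathfrak B$ satisfies $K|A|\le S(A)\le\frac K2|A|+z^{-K/2}\|A\|$.
\end{proof}

Call a function $w\ge0$ on cells \emph{tame} if a.s., for every window, $z>1$ and $q\ge1$, we have $\sum_{I\in A}w(I)^q\le C\|A\|$ for all $j$ and $A$.

\begin{lemma}\label{lem:tame}
The functions $\Delta(I)/b_j$ and $\deg(I)$ are tame, and $\|\CN^1[A]\|\le C\|A\|$. Products of tame functions are tame. If $w$ is tame, then so is $I\mapsto\sum_{J\in\CN^1[I]}w(J)$.
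\end{lemma}
\begin{proof}
\emph{Step 1. Degrees.} We claim that, for fixed $A$,
\begin{equation}\label{eq:deg}
\p\Big[\sum_{I\in A}\deg(I)\ge x|A|\,\Big|\,\mathcal F_j\Big]\le(Ce^{-cx})^{|A|}.
\end{equation}
Take $r_j=1$, condition on the $j$-jumps, and reveal the cells from left to right. We first count later $X$-neighbors. Just before a cell $J$ is revealed, each earlier $I\in A$ has a possibly empty \emph{residual interval}, running from $\inf_I\CX$ to the right side of \eqref{eq:adj}. These intervals are disjoint and can only shrink. The cell $J$ is a neighbor of $I$ exactly when the interval is non-empty and $\CX$ goes below its top during $J$.

Call $J$ a \emph{trial} if $\CX$ goes below the top of the highest non-empty interval. By the strong Markov property, $\CX$ then goes one unit lower within $J$ with conditional probability at least $c$. Such a success shortens an interval by $1$ or empties it. So the number of successes is at most the sum over $I\in A$ of one plus the oscillation on $I$. These terms are i.i.d.\ with exponential tails. Chernoff's bound now gives \eqref{eq:deg} for the number of trials. A trial empties all but at most one of the intervals it enters, so the number of neighboring pairs is at most $|A|$ plus the number of trials.

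The same proof, run from right to left, counts earlier $X$-neighbors, since a reversed cell is again a killed L\'evy process. The $Y$-neighbors are handled by time reversal.

\emph{Step 2. Tameness.} Let $w$ be one of the two functions and fix $q'$. By \eqref{eq:deg}, or by (L1) and the moment bounds for $\Delta$, the family of sets on which $w>x$ satisfies the hypothesis of Lemma~\ref{lem:animal} with $\vartheta=x^{-q'}$ when $x$ is large. The exceptional probabilities are summable over $j$ and dyadic $x$. So $|A\cap\{w>x\}|\le x^{-cq'}\|A\|$ for all but finitely many $(j,x)$. Take $cq'>q$ and sum over $x$.

\emph{Step 3. Closure properties.} By \eqref{eq:adj}, the $i$-cells containing two neighbors are equal or neighbors. So for $1<z'<z$,
\[ \|\CN^1[A]\|_z\le\sum_iz^{j-i}|\CN^1[A_i]|\le C\sum_iz^{j-i}\|A_i\|_{z'}\le C\|A\|_z . \]
Products are tame by the Cauchy--Schwarz inequality. If $w$ is tame, then
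\[ \sum_{I\in A}\sum_{J\in\CN^1[I]}w(J)^q\le\sum_{J\in\CN^1[A]}(1+\deg J)\,w(J)^q\le C\|A\| . \]
So the maximum of $w$ on $\CN^1[I]$ is tame, and we multiply it by $1+\deg(I)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:peierls}]
By Lemmas~\ref{lem:complete} and~\ref{lem:mass}, for each $\vartheta\in(0,1)$ there is $\epsilon$ such that the defect mass is at most $\vartheta$ for all large $L$, uniformly in $j$. We claim that
\begin{equation}\label{eq:stars}
\p[A\text{ is a disjoint union of defects}\,|\,\mathcal F_j]\le(C\vartheta^{1/3})^{|A|}.
\end{equation}
By \eqref{eq:adj}, there are no cells $I<I'<J<J'$ for which both $I,J$ and $I',J'$ are $X$-neighbors. The same holds for $Y$. The number of non-crossing graphs on $|A|$ ordered points is exponential in $|A|$. So there are at most $C^{|A|}$ ways to group $A$ into defects and to specify their centers and kinds. Fix one. It has at least $|A|/3$ groups. Joining each center to the other cells of its group gives a forest on $A$.

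Condition also on all the decorated cells, and take $r_j=1$. For two consecutive members of $A$, consider the sum of the first coordinates of the $j$-jumps between them. These $|A|-1$ sums are independent. Their densities are at most $1$, because each jump is split uniformly and has size at least $1$. Up to a sign and a known constant, each offset is the total of the sums between its two cells.

Extend the forest to a spanning tree of $A$ by adding edges between consecutive members. The linear map from the sums to their totals along the edges of any spanning tree is invertible over $\Z$, so it has determinant $\pm1$. Given the sums which correspond to the added edges, the offsets therefore have a joint density bounded by $1$. So the conditional probability that all groups are defects is at most the product of the Lebesgue measures of their sets of bad offsets. The groups are disjoint, so averaging with (L1) gives \eqref{eq:stars}.

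By Lemma~\ref{lem:animal} and the Borel--Cantelli lemma, for small $\vartheta$ and all large $j$, each disjoint union of defects $A'$ in a given window has $|A'|\le\vartheta^c\|A'\|$. Given $A$, let $A'\subseteq\CN^3[A]$ be the union of a maximal disjoint family of defects with centers in $\CN^2[A]$. Every defect with center in $\CN^2[A]$ meets $A'$. So the cells of $A$ within distance $2$ of a center lie in $\CN^3[A']$. By Lemma~\ref{lem:tame} and the Cauchy--Schwarz inequality,
\[ |\CN^3[A']|\le C|A'|^{1/2}\|A'\|^{1/2}\le C\vartheta^{c/2}\|A\| . \]
By the same lemma, at most $C\|A\|/L$ cells of $A$ have $|\CN^4[I]|>L$. All of this holds simultaneously for countably many choices of the parameters. We take $\vartheta$ small and then $L$ large.
\end{proof}

\section{Uniqueness of the limit}\label{sec:unique}

\subsection{The cells visited by a flow}

Fix a realization for which the preceding almost sure statements hold, and fix two points $x,y$. We call the cells in their nested sequences \emph{terminal}. Choose vertices $x_N,y_N$ which, at each level, belong to the corresponding terminal cell for large $N$. Then $d(x_N,y_N)/b(N)\to D(x,y)$.

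Let $\theta_N$ be a finitely supported acyclic unit flow from $x_N$ to $y_N$ whose cost is within $1$ of $d(x_N,y_N)$. It is the mean of a random simple path $\gamma_N$ which uses each edge $e$ with probability $|\theta_N(e)|$. Consider a sealed gate which contains neither $x_N$ nor $y_N$. The restriction of $\theta_N$ to it is a flow between its two ends. So its cost there is at least the value of the gate times the $p$th power of the probability that $\gamma_N$ uses the top edge.

By Lemma~\ref{lem:enclose}, $x$ and $y$ are enclosed by pairs of sealed gates with arbitrarily large values. Hence $\gamma_N$ stays in a large window with probability close to $1$, and we condition it to do so. Pass to a subsequence along which
\[ f(I)=\lim\Pr[\gamma_N\text{ visits }I],\qquad\varphi(g)=\lim\Pr[\gamma_N\text{ uses the top edge of }g] \]
exist for all cells $I$ and all gates $g$ of blocks. Here $\Pr$ refers only to the choice of the path. Call a gate \emph{admissible} if it is sealed for large $N$ and lies in a non-terminal cell. Given $\CE>D(x,y)$, we can choose the window so that
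\begin{equation}\label{eq:energy}
\sum_{g\in\Gamma}\varphi(g)^pV(g)\le\CE\quad\text{for every disjoint family $\Gamma$ of admissible gates.}
\end{equation}

Let $F_j$ be the sum of $f(I)^p$ over the $j$-cells. As $f$ increases when a cell is replaced by a larger one, the sets $A^t=\{I\text{ a $j$-cell}:f(I)^p>t\}$ satisfy
\begin{equation}\label{eq:layer}
\int_0^\infty\|A^t\|\,dt\le\sum_{i\le j}z^{j-i}F_i .
\end{equation}
Apply Proposition~\ref{prop:peierls} with some $\delta>0$. Suppose that $I\notin\CB_j$ and that $\CN^2[I]$ contains no terminal cell. A path from $I$ to $y_N$ has to leave $\CN^2[I]$, so Proposition~\ref{prop:confine} gives
\begin{equation}\label{eq:flux}
f(I)\le\sum_{g\text{ a gate of a cell of }\CN^2[I]}\varphi(g).
\end{equation}
The sum has at most $L^2$ terms, and each gate occurs for at most $L$ such cells $I$. These gates are disjoint and admissible, and they have $V(g)\ge c_0b_{j+L}$. By Lemma~\ref{lem:tame}, at most $Cz^j$ cells are within distance $2$ of a given one. Using \eqref{eq:energy} for the cells above and \eqref{eq:layer} for $\CB_j$, we obtain for large $j$
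\begin{equation}\label{eq:rec}
F_j\le C_L\CE/b_j+\delta\sum_{i\le j}z^{j-i}F_i+Cz^j .
\end{equation}
Unless stated otherwise, we now take $z=2^{(1-\beta)/2}$, so that $b_j/b_i\le Cz^{-2(j-i)}$ for $i\le j$.

\begin{lemma}\label{lem:count}
We have $\sup_jb_jF_j<\infty$.
\end{lemma}
\begin{proof}
Use the trivial marking at every level. Then \eqref{eq:rec} gives $b_jF_j\le C_L\CE+C+C\delta\max_{i\le j}b_iF_i$ for all large $j$. Take $\delta$ with $C\delta\le1/2$.
\end{proof}

\subsection{Comparing two limits}

Consider two limits coupled as in Section~\ref{subsec:cells}, with maps $G$ and $G'$. We transfer the flow from $G$ to $G'$. For a finite disjoint family $\Gamma$ of admissible gates, let $F_j^\Gamma$ be the sum of $f(I)^p$ over the $j$-cells which are not contained in a gate of $\Gamma$.

\begin{lemma}\label{lem:transfer}
There is $C$ such that, for all $\Gamma$ and all $j,K\ge0$,
\[ D'(x,y)^{1/p}\le\Big(\sum_{g\in\Gamma}\varphi(g)^pV'(g)\Big)^{1/p}+C\Big(\frac{b_j'}{b_j}\big(z^Kb_jF_j^\Gamma+z^{-K}\big)\Big)^{1/p}. \]
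\end{lemma}
\begin{proof}
We measure costs in $G'$ in rescaled units. Let $J$ be a $j$-cell starting at $a$. As in \eqref{eq:pair}, every vertex of $G'[J]$ is within $\Delta'(J)+o(1)$ of the part of the branch $a,\se(a),\se^2(a),\dots$ which lies at heights at least $\min_JX$. Far enough along the subsequence, this part passes through exactly the earlier $X$-neighbors $J'$ of $J$, and it crosses each at a cost of at most $\Delta'(J')+o(1)$. The same holds in reversed time for the later $Y$-neighbors. Consequently, if $J$ equals $I$ or is a neighbor of $I$, any vertex of $G'[I]$ can be joined to any vertex of $G'[J]$ by a unit flow supported in $\CN^2[I]$ of cost at most $Cw(I)b_j'+o(1)$. Here
\[ w(I)=\sum_{J'\in\CN^2[I]}\Delta'(J')/b_j'. \]

If $\gamma_N$ enters a gate of $\Gamma$, it leaves at the other end. Delete these crossings and record the cells visited. This gives a sequence of cells, none contained in a gate of $\Gamma$, in which consecutive cells are neighbors or contain the two ends of a crossed gate. Erase its loops. We build a unit flow in $G'$ along the remaining sequence. In each gate we use the optimal flow for $V'$, and for each cell $I$ we use one flow as in the previous paragraph.

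Now average over $\gamma_N$. The gates are disjoint, so their part of the mean flow has limiting cost at most $\sum_g\varphi(g)^pV'(g)$. The part attached to $I$ has limiting cost at most $Cf(I)^pw(I)b'_j$. Its support meets the supports of at most $|\CN^4[I]|$ such parts. So the sum of these parts has limiting cost at most
\[ Cb_j'\sum_If(I)^pw(I)|\CN^4[I]|, \]
where $I$ ranges over the cells counted in $F_j^\Gamma$. The function $w(I)|\CN^4[I]|$ is tame. Apply this to the level sets of $f^p$ among these cells, using $|A_i|\le|A|$ for $i>j-K$ and arguing as in \eqref{eq:layer} for the other $i$. We find that the last sum is at most
\[ Cz^KF_j^\Gamma+C\sum_{i\le j-K}z^{j-i}F_i\le Cz^KF_j^\Gamma+Cz^{-K}/b_j, \]
by Lemma~\ref{lem:count}. Minkowski's inequality completes the proof.
\end{proof}

With $\Gamma=\emptyset$ and $K=0$, the lemma gives $D'(0,1)\le Cb_j'/b_j$ for all $j\ge0$. By \eqref{eq:pos} and symmetry, it follows that
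\begin{equation}\label{eq:same}
b_j'\asymp b_j\qquad(j\ge0).
\end{equation}

\begin{proposition}\label{prop:compare}
Let $\lambda>0$. Suppose that, for infinitely many $j\geq0$, there is a marking at level $j$ whose gates satisfy $V'\le\lambda V$. Then $D'\le\lambda D$ a.s.
\end{proposition}
\begin{proof}
Fix $x,y,\CE$ as above and $\delta>0$. Apply Proposition~\ref{prop:peierls} to these markings. Among the levels which it provides, we choose $j_1<j_2<\cdots$, together with finite disjoint families $\emptyset=\Gamma_0\subseteq\Gamma_1\subseteq\cdots$ of admissible marked gates.

Given $\Gamma_{k-1}$, choose $j=j_k$ so large that $(1+|\Gamma_{k-1}|)z^jb_j\le\delta$. Let $Q$ be the set of $j$-cells which are terminal or contain an endpoint of a gate of $\Gamma_{k-1}$. Consider the $j$-cells within distance $2$ of the window which are not in $Q$, are not contained in a gate of $\Gamma_{k-1}$, and are not centers of defects. We obtain $\Gamma_k$ by adding the gates of all these cells.

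Let $I$ be a cell in the window which is counted in $F_j^{\Gamma_{k-1}}$, with $I\notin\CB_j\cup\CN^2[Q]$. A path from $I$ cannot enter a gate of $\Gamma_{k-1}$ while it stays in $\CN^2[I]$, because it would have to visit $Q$. So \eqref{eq:flux} holds with the sum restricted to $\Gamma_k\setminus\Gamma_{k-1}$. The argument for \eqref{eq:rec}, combined with Lemma~\ref{lem:count}, now gives
\[ b_{j_k}F_{j_k}^{\Gamma_{k-1}}\le C_L\sum_{g\in\Gamma_k\setminus\Gamma_{k-1}}\varphi(g)^pV(g)+C\delta, \]
where $C$ does not depend on $\delta$. By \eqref{eq:energy}, the first term is summable in $k$. So the left side is at most $2C\delta$ for some $k$. Lemma~\ref{lem:transfer}, \eqref{eq:energy} and \eqref{eq:same} then give
\[ D'(x,y)^{1/p}\le(\lambda\CE)^{1/p}+C(z^K\delta+z^{-K})^{1/p}. \]
Let $\delta\to0$, then $K\to\infty$, and finally $\CE\downarrow D(x,y)$.
\end{proof}

\subsection{Conclusion of the proof}

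\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:walk}]
\emph{Step 1. Convergence.} Take two coupled limits, with the same constants $c_*,c_0$. The event $E_j\cap E_j'$ has probability at least $1/2$. Let $\lambda_j$ be a median, conditionally on this event, of the ratio $V'/V$ for the gate of a $j$-block. The parts of $E_j\cap E_j'$ on which $V'\le\lambda_jV$ and on which $V'\ge\lambda_jV$ are both markings. By \eqref{eq:same}, $\lambda_j\asymp1$, so $\lambda_j$ converges along a subsequence to some $\lambda\in(0,\infty)$. Proposition~\ref{prop:compare}, applied with constants decreasing to $\lambda$, gives $D'\le\lambda D$. With the roles exchanged, it gives $D\le D'/\lambda$. Hence $D'=\lambda D$ a.s.

From now on we normalize by $\fa(n)$ in place of $b(N)$, which multiplies each limit by a constant. Then \eqref{eq:norm} forces $\lambda=1$. So all subsequential limits of the pair $(W,D)$ have the same law, whatever the step distribution. If the two limits come from the same subsequence, then $D$ and $D'$ are conditionally i.i.d.\ given $W$ and are equal. Thus $D$ is a function of $W$. Together with Theorem~\ref{thm:tight}, this proves \eqref{eq:conv} for each $p$, the joint convergence, and Theorem~\ref{thm:walk}.

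\emph{Step 2. The two metrics define the same space.} Suppose that $D_p(x,y)=0$ for one value of $p$. Then $\theta_N$ has cost $o(b(N))$, so $\varphi(g)=0$ for every admissible gate of positive value. By a diagonal argument, we can take $\gamma_N$ to be a deterministic path which eventually avoids the top edge of each of these countably many gates. For this path, $F_j$ is the number of $j$-cells visited, and \eqref{eq:rec} holds without its first term, for every $z>1$ and $\delta>0$. It follows that $F_j\le2^{o(j)}$. For both metrics, the largest diameter of a $j$-cell in the window decays exponentially, by \eqref{eq:diam}. So $D_1(x,y)=D_2(x,y)=0$.

The two pseudo-metrics therefore define the same quotient $\CS$. Both are continuous on the compact set of points in a window, and for both of them bounded sets lie in windows. So they induce the same topology.

\emph{Step 3. The exponent.} For $c>0$, the variables $d(0,\lfloor cn\rfloor)/\fa(n)$ converge in law to $D(0,c)\in(0,\infty)$. By \eqref{eq:norm}, $\fa(\lfloor cn\rfloor)/\fa(n)$ has a positive limit. So $\fa$ is regularly varying with some index $\chi$, and $D(c\,\cdot,c\,\cdot)$ has the law of $c^\chi D$. As $\fa(n)\asymp b(N)$, the bounds \eqref{eq:b} give $(1-\beta)/\alpha\le\chi\le1/\alpha$, and $b_j\asymp2^{-\alpha\chi j}$.

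By \eqref{eq:diam}, a window is covered by $O(2^{\alpha j})$ sets of diameter at most $2^{-\alpha\chi j+o(j)}$. So the dimension is at most $1/\chi$. For the lower bound, the variables $2^{\chi k}\inf_{|t|\ge2^{-k}}D(0,t)$ form a stationary sequence, and they are positive by \eqref{eq:pos}. By the ergodic theorem, they exceed a random positive constant on a set of $k$ whose gaps are $o(k)$. Hence the ball of radius $r$ about $o$ has mass at most $r^{1/\chi+o(1)}$ as $r\to0$. By stationarity in time and Fubini's theorem, the same holds at $\mu$-a.e.\ point. The mass distribution principle shows that the dimension is at least $1/\chi$.
\end{proof}

\end{document}
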